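\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\erk}{erk}
\DeclareMathOperator{\qrk}{qrk}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\title{The Ananyan--Hochster principle for holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Polynomials of bounded degree in many variables are built from boundedly many polynomials that behave like generic ones. We prove a form of this principle with no bound on the degree, valid for all holomorphic functions. Either the restrictions of a function to $m$-dimensional affine subspaces have Zariski dense $k$-jets, or the function is an envelope of a family of polynomials of degree less than $k$ with $O_k(m^{k-1})$ parameters; this order of growth is optimal. For tuples of functions we prove an analog of the small subalgebra theorem. Our main tool is an invariant, the envelope rank, that extends the q-rank of cubic forms. We also show that a variety whose lines through a general point have codimension $c$ is fibered over a base of dimension at most $c$ by varieties of degree at most $(c+1)^{3c+1}$.
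\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V=\bC^n$, let $\Omega\subset V$ be a domain, and let $F\colon\Omega\to\bC^r$ be holomorphic. Write $J(m,k)$ for the space of polynomials in $m$ variables of degree at most $k$ without constant term. For $x\in\Omega$, Taylor expansion gives a polynomial map
\[
\Hom(\bC^m,V)\to J(m,k)^r,\qquad A\mapsto \big(\text{the $k$-jet of } u\mapsto F(x+Au)-F(x)\big).
\]
We call $F$ {\bf $(m,k)$-universal} if this map is dominant for some $x$. Thus $F$ fails to be universal whenever its restrictions to $m$-dimensional affine subspaces satisfy a common non-trivial algebraic relation among their derivatives of orders $1,\ldots,k$. Our subject is the following problem.

\begin{question}\label{ques}
Fix $m$ and $k$. Do the functions that are not $(m,k)$-universal have a description whose complexity depends only on $m$ and $k$?
\end{question}

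For polynomials of bounded degree the answer is known. Derksen, Eggermont and Snowden \cite{DES} showed that a cubic form either has dense restrictions to $m$ variables or is a sum of boundedly many products, and deduced that the space of cubics is topologically noetherian. Draisma \cite{Dr} proved noetherianity for all polynomial functors, and the dichotomy was extended in \cite{BDE,KZ,BDDE}. The small subalgebra theorem of Ananyan and Hochster \cite{AH}, which gave Stillman's conjecture, is the corresponding structure theorem for tuples. The bounds in these results are independent of $n$, but they depend on the degree. We answer Question~\ref{ques} without any such hypothesis.

\begin{theorem}\label{thm:main}
Given $m\ge1$ and $k\ge2$ there is a number $C$ with the following property. Let $f\colon\Omega\to\bC$ be holomorphic and not $(m,k)$-universal. Then near each point of a dense open subset of $\Omega$ we have $f(x)=\Phi(t(x))$, where $\Phi$ is a holomorphic function of $c\le C$ variables and $t(x)\in\bC^c$ is the solution, given by the implicit function theorem, of equations
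\[
Q_1(t,x)=\cdots=Q_c(t,x)=0
\]
that are holomorphic in $t$ and polynomial of degree $<k$ in $x$.
\end{theorem}

In other words, everything in $f$ that is transcendental, or of high degree, takes place in at most $C$ variables. Conversely, a function of this form is not $(m',k)$-universal once $m'$ is large in terms of $c$ and $k$.

\subsection{Small subalgebras}

Theorem~\ref{thm:main} is the first case of a result on tuples.

\begin{definition}\label{def:sup}
Let $F$ and $G$ be holomorphic maps, defined near a point of $V$, with values in $\bC^r$ and $\bC^s$. We say that $F$ is a {\bf $k$-superposition over $G$ of size $c$} if there is a holomorphic map $t(x)$ with values in $\bC^c$ such that, near the given point,
\[
F(x)=\Phi(G(x),t(x)),\qquad Q(G(x),t(x),x)=0.
\]
Here $\Phi(z,t)$ is holomorphic; $Q(z,t,x)\in\bC^c$ is holomorphic in $(z,t)$ and polynomial of degree $<k$ in $x$; and $\partial Q/\partial t$ is invertible at $(G(x),t(x),x)$.
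\end{definition}

\begin{theorem}\label{thm:small}
Fix $r\ge1$ and $k\ge2$.
\begin{enumerate}
\item[(a)] For every function $\mu$ from non-negative to positive integers there is a number $C$ such that the following holds. Near each point of a dense open set, every holomorphic $F\colon\Omega\to\bC^r$ is a $k$-superposition of size $c\le C$ over a $(\mu(c),k)$-universal tuple of at most $r$ functions.
\item[(b)] For every $c$ there is an $m$ such that a tuple of $r$ functions that is a $k$-superposition of size $c$ over fewer than $r$ functions is not $(m,k)$-universal.
\end{enumerate}
\end{theorem}

The empty tuple counts as universal. Part~(a) has the shape of \cite[Theorem~B]{AH}, with superpositions in place of subalgebras and universality in place of high strength. Part~(b) is the parameter count that Hilbert and Ostrowski \cite{Os} used, in connection with Hilbert's thirteenth problem, to show that superpositions satisfy algebraic differential equations. For equations that hold on all affine subspaces of a given dimension, our theorems say that superposition is the only source of solutions.

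\subsection{Overview of proof}

The proofs are organized around one invariant.

\begin{definition}\label{def:erk}
Let $k\ge2$. The {\bf envelope rank} $\erk_k(f)$ of a holomorphic function $f$ is the least $c$ for which, on some non-empty open set,
\[
f(x)=P(t(x),x),\qquad \frac{\partial P}{\partial t}(t(x),x)=0,
\]
with $t(x)\in\bC^c$ holomorphic, and with $P(t,x)$ holomorphic in $t$ and polynomial of degree $<k$ in $x$.
\end{definition}

\begin{example}\label{ex:erk}
If $p_1,\ldots,p_a$ are polynomials of degree $<k$ and $\Phi$ is holomorphic, then $\erk_k\Phi(p_1,\ldots,p_a)\le2a$: use $P=\Phi(t)+\sum s_i(p_i(x)-t_i)$, with parameters $(s,t)$.
\end{example}

\begin{example}\label{ex:cubic}
The number $\erk_2(f)$ is the generic rank of the Hessian of $f$. This is the classical description of developable hypersurfaces as envelopes of hyperplanes. If $f$ is a cubic form, its q-rank $\qrk(f)$ is the least number of linear forms generating an ideal that contains $f$ \cite{DES}, and we have $\qrk(f)\le\erk_3(f)\le2\qrk(f)$. Both assertions are checked in Remark~\ref{rmk:cubic}.
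\end{example}

Envelope rank governs universality, with explicit bounds.

\begin{theorem}\label{thm:erk}
Let $f$ be holomorphic, $m\ge1$ and $k\ge2$.
\begin{enumerate}
\item[(a)] If $\erk_k(f)>\binom{m+k}{k-1}$ then $f$ is $(m,k)$-universal.
\item[(b)] If $(k-1)\erk_k(f)<m$ then $f$ is not $(m,k)$-universal.
\end{enumerate}
The bound in \textup{(a)} is optimal up to a factor depending only on $k$.
\end{theorem}

Here is the idea. If $f$ is not universal, a differentiation argument from \cite{Dr,BDE} shows that one of its Taylor coefficients, say the $k$th, is a form with a singular locus of bounded codimension. This singular locus is exactly the set of $x$ at which the Taylor polynomial of degree $k-1$, evaluated at $x$, is stationary under motion of its center. So $f$ is the envelope of its own Taylor polynomials, with centers confined to a submanifold of bounded dimension. For a tuple, only one linear combination of the Taylor coefficients is singular, and it varies from point to point. We then show that certain lines osculating the graph of $F$ fail to fill the ambient space. They must therefore meet the graph again in a set of excess dimension, and this excess allows us to eliminate one function.

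\subsection{Uniformity in the degree}

The theory has consequences for polynomials and rational functions in which neither the degree nor the number of variables appears.

\begin{theorem}\label{thm:forms}
Given $m\ge1$ and $k\ge2$ there is a number $C$ such that a form of any positive degree is either $(m,k)$-universal or lies in an ideal generated by at most $C$ forms of positive degree $<k$.
\end{theorem}

In particular, every form of degree $d\ge k$ and of large strength is $(m,k)$-universal, with a threshold independent of $d$. In bounded degree, large strength is equivalent to having a singular locus of large codimension \cite{AH}. Universality in unbounded degree does not need the latter property; the determinant is an example (\S\ref{sec:ex}). The next result is a global form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:rat}
Let $f$ be a rational function on $V$ that is not $(m,k)$-universal, and put $c=\binom{m+k}{k-1}$. Then $f$ factors through a dominant rational map $V\dashrightarrow T$ with $\dim T\le c$ whose general fiber is irreducible of degree at most $(c+1)^{3c+1}$.
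\end{theorem}

\subsection{Varieties with many lines}

Theorem~\ref{thm:rat} comes from a statement in projective geometry. An $n$-dimensional variety carries at most a $(2n-2)$-dimensional family of lines. Segre \cite{Se} showed that if it carries one of dimension $2n-3$ then it is a linear space, a quadric, or a one-parameter family of linear spaces. Rogora \cite{Ro} treated dimension $2n-4$ under an assumption on the codimension. The following holds for every deficiency.

\begin{theorem}\label{thm:segre}
Let $X\subset\bC^N$ be an irreducible variety of dimension $n$, covered by an irreducible family of lines of dimension $2n-2-c$. Then there is a dominant rational map $X\dashrightarrow T$ with $\dim T\le c$ whose general fiber is irreducible of degree at most $(c+1)^{3c+1}$.
\end{theorem}

Here ``covered'' means that the union of the lines is dense, and $X$ may have arbitrary singularities. Quotients by chains of curves, and degree bounds for their fibers in terms of the dimension, are well known \cite{Ca,KMM,HK}. The point of Theorem~\ref{thm:segre} is that the bound depends on $c$ alone.

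\begin{remark}
Our results describe a function near a general point, and only in characteristic zero. They do not address the question, also discussed in \cite{DES}, of whether finitely generated twisted commutative algebras are noetherian.
\end{remark}

\subsection{Outline of paper}

Section~\ref{sec:erk} relates envelope rank to singularities of Taylor coefficients. Theorems~\ref{thm:main}, \ref{thm:small}, \ref{thm:erk} and~\ref{thm:forms} are proved in \S\ref{sec:proof}, and Theorems~\ref{thm:rat} and~\ref{thm:segre} in \S\ref{sec:lines}. Section~\ref{sec:ex} contains two computations, the first of which gives the optimality in Theorem~\ref{thm:erk}.

\subsection{Notation and terminology}

A domain is a non-empty connected open set, and submanifolds are complex and locally closed. We write
\[
F(x+v)=\sum_{j\ge0}F^{[j]}_x(v),
\]
where $F^{[j]}_x$ is homogeneous of degree $j$ in $v$. For a form $h$ of degree at least two, $\Sing(h)\subset V$ is the cone on which the differential $dh$ vanishes; by Euler's identity $h$ vanishes there too. The zero set of an ideal $\fa$ is $Z(\fa)$. ``Almost all'' refers to Lebesgue measure.

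Dominance is the non-vanishing of a Jacobian minor. So if it holds at one $x\in\Omega$ then it holds off a proper analytic subset, and universality is unaffected by shrinking $\Omega$.

We use three standard facts on analytic sets (see \cite{Ch}). An analytic set is a countable union of submanifolds. The local dimension of the fibers of a holomorphic map is upper semi-continuous on the source. If the image of an analytic set under a holomorphic map to $\bC^n$ has interior points, then the map is a submersion at some smooth point.

\section{Basic properties of envelope rank}\label{sec:erk}

Throughout this section $f\colon\Omega\to\bC$ is holomorphic and $k\ge2$. The derivatives of $f(\tau+v)$ with respect to $\tau$ and to $v$ agree. Comparing terms of degree $j$ in $v$ gives an identity of covectors
\begin{equation}\label{eq:shift}
\partial_\tau\big(f^{[j]}_\tau(v)\big)=df^{[j+1]}_\tau(v).
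\end{equation}
Let $\Theta_j(\tau,x)=\sum_{l<j}f^{[l]}_\tau(x-\tau)$ be the Taylor polynomial of degree $<j$ with center $\tau$. By \eqref{eq:shift} its derivative in $\tau$ telescopes:
\begin{equation}\label{eq:taylor}
\partial_\tau\Theta_j(\tau,x)=df^{[j]}_\tau(x-\tau).
\end{equation}
Both identities hold for vector-valued maps as well.

We begin by showing that singular points of a Taylor coefficient persist in all later ones. This is close to the prolongation property of fundamental forms \cite{GH} and to Landsberg's results on osculating lines \cite{La}. Put
\[
\Sigma=\{(\tau,v)\in\Omega\times V : v\in\Sing(f^{[k]}_\tau)\}.
\]

\begin{proposition}\label{prop:persist}
Let $S\subset\Sigma$ be a submanifold that projects submersively to $\Omega$. Then $v\in\Sing(f^{[l]}_\tau)$ for all $(\tau,v)\in S$ and $l\ge k$. Consequently, for almost all $\tau$ we have $\Sing(f^{[k]}_\tau)\subset\Sing(f^{[l]}_\tau)$ for all $l\ge k$.
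\end{proposition}

\begin{proof}
Assume the first assertion for some $l\ge k$. The function $f^{[l]}_\tau(v)$ then vanishes on $S$, so its total differential kills the tangent spaces of $S$. Its derivative in $v$ is zero on $S$, and tangent vectors to $S$ have arbitrary $\tau$-components. Hence its derivative in $\tau$ is zero on $S$, and \eqref{eq:shift} gives the assertion for $l+1$.

Now write $\Sigma$ as a countable union of submanifolds. By Sard's theorem, almost every $\tau$ is a regular value of the projection on all of them. This gives the second assertion.
\end{proof}

The following lemma will be used twice to cut down the number of parameters.

\begin{lemma}\label{lem:trans}
Let $S\subset V\times V$ be a submanifold, with projections $\rho$ and $\pi$ to the first and second factors. Suppose that $\pi$ is a submersion and that $\rho$ has constant rank, with fibers of dimension $e$. Given $(\tau_0,x_0)\in S$, there are a submanifold $T\subset V$ of dimension $n-e$ and a holomorphic map $\tau$ from a neighborhood of $x_0$ to $T$ with $\tau(x_0)=\tau_0$ and $(\tau(x),x)\in S$.
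\end{lemma}

\begin{proof}
We have $\ker d\rho\cap\ker d\pi=0$ at the given point, so $\ker d\pi$ has a complement $W$ containing $\ker d\rho$. Locally $\rho(S)$ is a manifold. Choose a submanifold $T$ of it with tangent space $d\rho(W)$, which has dimension $n-e$. Then $\rho^{-1}(T)$ is a manifold with tangent space $W$, so $\pi$ is locally biholomorphic on it. Let $\tau$ be the inverse of this map followed by $\rho$.
\end{proof}

Let $b_k(f)$ be the maximum of $\codim\Sing(f^{[k]}_x)$ over $x\in\Omega$. By semi-continuity, the maximum is attained off a proper analytic subset.

\begin{proposition}\label{prop:sing}
We have $\erk_k(f)\le b_k(f)\le(k-1)\erk_k(f)$. Moreover, for all $x$ in some non-empty open set we have $f^{[k]}_x\in\fa^2$ for an ideal $\fa$ generated by $(k-1)\erk_k(f)$ forms of positive degree.
\end{proposition}

\begin{proof}
Take a regular value $\tau_0$ as in the proof of Proposition~\ref{prop:persist}. The fiber of $\Sigma$ over $\tau_0$ has dimension at least $n-b_k(f)$. So there is a submanifold $S\subset\Sigma$, submersive over $\Omega$, with fibers of dimension $e\ge n-b_k(f)$. Choose a local section $v(\tau)$ of $S$ near $\tau_0$, and for $\epsilon\ne0$ put
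\[
S_\epsilon=\{(\tau,\tau+\epsilon v):(\tau,v)\in S\}.
\]
Take $\epsilon$ small and work near the point $(\tau_0,\tau_0+\epsilon v(\tau_0))$. The map $\tau\mapsto\tau+\epsilon v(\tau)$ is locally biholomorphic, so the second projection of $S_\epsilon$ is a submersion. For $(\tau,x)\in S_\epsilon$, the Taylor series of $f$ with center $\tau$ converges at $x$, and its terms of degree $\ge k$ vanish by Proposition~\ref{prop:persist}. Thus $f(x)=\Theta_k(\tau,x)$ on $S_\epsilon$, and $\partial_\tau\Theta_k=0$ there by \eqref{eq:taylor}. Apply Lemma~\ref{lem:trans} and let $P$ be the restriction of $\Theta_k$ to $T\times V$. This shows $\erk_k(f)\le n-e\le b_k(f)$.

Now take $P$ and $t$ as in Definition~\ref{def:erk}, with $c=\erk_k(f)$. Fix a point $x_0$ of the open set and put $s_i(x)=t_i(x)-t_i(x_0)$. Expand $P(t(x_0),x)$ in its first argument around $t(x)$. The linear term vanishes, so
\begin{equation}\label{eq:square}
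f(x)-P(t(x_0),x)=\sum_{i,j}s_i(x)s_j(x)u_{ij}(x)
\end{equation}
with $u_{ij}$ holomorphic near $x_0$. The part of degree $k$ at $x_0$ on the left is $f^{[k]}_{x_0}$. On the right it lies in $\fa^2$, where $\fa$ is generated by the parts of degrees $1,\ldots,k-1$ of the $s_i$. Since $Z(\fa)\subset\Sing(f^{[k]}_{x_0})$ and $x_0$ ranges over an open set, $b_k(f)\le(k-1)c$.
\end{proof}

\begin{remark}\label{rmk:cubic}
For $k=2$ the proposition says that $\erk_2(f)$ is the generic rank of the Hessian. If $f$ is a cubic form then $f^{[3]}_x=f$, and \eqref{eq:square} puts $f$ in the ideal generated by the linear parts of the $s_i$. So $\qrk(f)\le\erk_3(f)$. Example~\ref{ex:erk} gives $\erk_3(f)\le4\qrk(f)$; to save a factor of two, write $f=\sum\ell_iq_i$ and use $P=\sum(t_iq_i(x)+s_i\ell_i(x)-s_it_i)$, with parameters $(s,t)$.
\end{remark}

\section{Proofs of the local theorems}\label{sec:proof}

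Fix $m\ge1$ and $k\ge2$, and put $M=\binom{m+k}{k-1}$. We need the following form of the small subalgebra theorem.

\begin{theorem}[{\cite[Corollary~B]{AH}}]\label{thm:AH}
Given $a,d,\eta\ge1$ there is a number $B$, independent of $n$, such that any $a$ forms on $V$ of degrees between $1$ and $d$ lie in $\bC[g_1,\ldots,g_c]$. Here $c\le B$, the $g_i$ are forms of degrees between $1$ and $d$, they form a regular sequence, and the quotient by the ideal they generate satisfies Serre's condition $R_\eta$.
\end{theorem}

The ideal $(g_1,\ldots,g_c)$ is then prime. By the Jacobian criterion, the $dg_i$ are linearly independent on its zero set outside a closed subset of dimension $<n-c-\eta$, which is empty if this number is at most zero.

The next lemma is the differentiation argument of \cite{Dr,BDE}, arranged for tuples of forms of several degrees.

\begin{lemma}\label{lem:deriv}
For $1\le i\le r$ and $1\le l\le k$ let $h_{i,l}$ be a form of degree $l$ on $V$. Suppose that the map $\Hom(\bC^m,V)\to J(m,k)^r$ sending $A$ to $(\sum_lh_{i,l}\circ A)_i$ is not dominant. Then there are $j\le k$, a non-zero $\lambda\in\bC^r$, and an ideal $\fa$ generated by at most $rM$ forms of positive degree $<j$, such that
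\[
h_{i,l}\in\fa\quad\text{for all $i$ and all $l<j$},\qquad\sum_i\lambda_ih_{i,j}\in\fa^2.
\]
\end{lemma}

\begin{proof}
Let $j$ be least such that the coefficients of the $h_{i,l}\circ A$ with $l\le j$ are algebraically dependent functions of $A$. Let $R$ be a non-zero relation among them of least degree. It involves a coordinate of degree $j$. The partial derivative of $R$ in that coordinate is not a relation, so we can fix an $A$ at which it is non-zero.

Expand
\[
h_{i,l}(Au+v)=\sum_{|\beta|+a=l}u^\beta y_{i,\beta,a}(v),
\]
where $y_{i,\beta,a}$ has degree $a$. Let $\fa$ be generated by the $y_{i,\beta,a}$ with $1\le a<j$ and $|\beta|+a\le j$. There are $r\sum_{b=1}^{j-1}\binom{m+b}{b}\le rM$ of these, and they include the $h_{i,l}=y_{i,0,l}$ with $l<j$.

Let $\xi$ be a linear form on $\bC^m$. Apply the relation $R$ to the linear map $u\mapsto Au+\xi(u)v$, and expand around $v=0$. In the part of degree $j$ in $v$, the terms of order at least two in the Taylor expansion of $R$ lie in $\fa^2$. The terms of order one contribute $\sum_i\lambda_ih_{i,j}(v)$, where $\lambda_i$ is the derivative of $R$ in the direction of $\xi^j$, placed in the $i$th factor. The powers $\xi^j$ span the forms of degree $j$, so $\lambda\ne0$ for a suitable $\xi$.
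\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erk}]
(a) Suppose that $f$ is not universal. If $f$ is constant there is nothing to prove. Otherwise choose $x$ with $df(x)\ne0$ at which all the maxima $b_2(f),\ldots,b_k(f)$ are attained. Apply Lemma~\ref{lem:deriv} to the forms $f^{[l]}_x$. It gives $2\le j\le k$ with $b_j(f)\le M$. By Proposition~\ref{prop:sing}, $\erk_k(f)\le\erk_j(f)\le M$.

(b) Take $x$ and $\fa$ as in Proposition~\ref{prop:sing}. Fewer than $m$ forms of positive degree have a common non-trivial zero on $\bC^m$. So $f^{[k]}_x\circ A$ has a non-zero singular point for every $A$, and its discriminant vanishes. This holds for all $x$ in an open set, so $f$ is not universal.

Optimality is Proposition~\ref{prop:exp}.
\end{proof}

\begin{proposition}\label{prop:cone}
Suppose that $f$ is not $(m,k)$-universal. For almost all $x$ there is an ideal $\fa$, generated by at most $M$ forms of positive degree $<k$, such that $f^{[l]}_x$ vanishes on $Z(\fa)$ for every $l\ge1$.
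\end{proposition}

\begin{proof}
If $f$ is constant take $\fa=0$. Otherwise $df(x)\ne0$ for almost all $x$, and Lemma~\ref{lem:deriv} gives $\fa$ and $j\ge2$. The forms $f^{[l]}_x$ with $1\le l<j$ lie in $\fa$, and $Z(\fa)\subset\Sing(f^{[j]}_x)$. Proposition~\ref{prop:persist}, applied in each degree from $2$ to $k$, takes care of $l\ge j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Suppose that $f$ is a form of degree $d\ge1$ that is not universal. We have $f^{[d]}_x=f$, so $f$ vanishes on the set $Z(\fa)$ of Proposition~\ref{prop:cone}. By Theorem~\ref{thm:AH}, $\fa$ lies in a prime ideal generated by boundedly many forms of positive degree $<k$. This prime contains $f$ by the Nullstellensatz.
\end{proof}

We turn to tuples. The forms produced by Theorem~\ref{thm:AH} must be chosen to vary holomorphically, and the next lemma allows this.

\begin{lemma}\label{lem:lift}
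Let $h\colon\Omega\to\bC^a$ be holomorphic. Let $E_i\subset\bC^a\times\bC^{b_i}$ be finitely many constructible sets whose projections cover $h(\Omega)$. Then on some non-empty open set $h$ lifts to a holomorphic map into one of the $E_i$.
\end{lemma}

\begin{proof}
The Zariski closure $Y$ of $h(\Omega)$ is irreducible, so some $E_i\cap(Y\times\bC^{b_i})$ dominates it. By generic smoothness, this set contains a smooth variety mapping submersively onto a dense open subset of the smooth locus of $Y$. That subset meets $h(\Omega)$, and we compose $h$ with a local section.
\end{proof}

The main step removes one function from a tuple that is not universal.

\begin{proposition}\label{prop:step}
There is a number $B=B(r,m,k)$ such that, if $F\colon\Omega\to\bC^r$ is not $(m,k)$-universal, then near some point of $\Omega$ it is a $k$-superposition of size at most $B$ over at most $r-1$ functions.
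\end{proposition}

\begin{proof}
{\it Step 1: a family of cones.} For each $\tau\in\Omega$, apply Lemma~\ref{lem:deriv} to the Taylor coefficients of $F$ at $\tau$, and then apply Theorem~\ref{thm:AH} to the generators of $\fa$, with $\eta=r$. We obtain $j\le k$ and forms $g=(g_1,\ldots,g_c)$ of positive degree $<k$, with $0\le c\le B$, such that:
\begin{enumerate}
\item[(i)] $F^{[1]}_\tau,\ldots,F^{[j-1]}_\tau$ vanish on $Z(g)$, and so does $\lambda\cdot dF^{[j]}_\tau$ for some non-zero $\lambda\in\bC^r$;
\item[(ii)] $Z(g)$ has dimension $n-c$, and the subset of $Z(g)$ where the $dg_i$ are linearly dependent is empty or has dimension at most $n-c-r$.
\end{enumerate}
There are finitely many choices for $j$, $c$ and the degrees. For each choice, (i) and (ii) are constructible conditions on $(F^{[1]}_\tau,\ldots,F^{[k]}_\tau,g)$. By Lemma~\ref{lem:lift} we may shrink $\Omega$ so that $j$ and $c$ are constant and $g=g_\tau$ depends holomorphically on $\tau$. Put
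\[
Q(\tau,x)=g_\tau(x-\tau),\qquad Y=\{(\tau,x)\in\Omega\times V:Q(\tau,x)=0\}.
\]
By (ii), the open subset $Y^\circ\subset Y$ on which $\partial_xQ$ has rank $c$ is dense. It is a manifold of dimension $2n-c$.

{\it Step 2: the cones do not fill $V\times\bC^r$.} Define $\varphi\colon Y\to V\times\bC^r$ by $\varphi(\tau,x)=(x,F(\tau))$. Let $\Theta_j$ be the Taylor polynomial of $F$. By (i) we have $\Theta_j(\tau,x)=F(\tau)$ on $Y$. Differentiate this along a tangent vector $(\delta\tau,\delta x)$ to $Y^\circ$, and pair the result with the vector $\lambda$ belonging to $\tau$. By \eqref{eq:taylor} and (i), $\lambda\cdot\partial_\tau\Theta_j=0$. Hence
\[
\lambda\cdot\partial_x\Theta_j(\tau,x)\,\delta x=\lambda\cdot dF(\tau)\,\delta\tau.
\]
As $\lambda\ne0$, this is a non-trivial linear condition on the image of $d\varphi$. So $\varphi$ has rank at most $n+r-1$ on $Y^\circ$. By semi-continuity, the fibers of $\varphi$ have dimension at least
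\[
(2n-c)-(n+r-1)=n-c-r+1
\]
at every point of $Y$.

{\it Step 3: excess intersection with the graph.} Let
\[
S=\{(\tau,x)\in Y: x\in\Omega,\ F(x)=F(\tau)\},
\]
with projections $\rho(\tau,x)=\tau$ and $\pi(\tau,x)=x$. The fiber $\pi^{-1}(x)$ equals $\varphi^{-1}(x,F(x))$, and it contains $(x,x)$. So $\pi$ maps onto $\Omega$, and it is a submersion at some smooth point of $S$. We may also assume that $\rho$ has constant rank near this point, and we replace $S$ by a small neighborhood of it.

By Step~2, $\dim S\ge n+(n-c-r+1)$. The fibers of $\rho$ therefore have dimension $e\ge n-c-r+1$. The fiber over $\tau$ lies in $\tau+Z(g_\tau)$, so by (ii) it meets $Y^\circ$. Apply Lemma~\ref{lem:trans} at a point of $S\cap Y^\circ$. We obtain a manifold $T$ of dimension $n-e\le c+r-1$ and a holomorphic map $\tau(x)\in T$ such that
\[
F(x)=F(\tau(x)),\qquad Q(\tau(x),x)=0.
\]

{\it Step 4: solving for the parameters.} Restrict $Q$ to $T\times V$. Differentiating the last equation gives $\partial_\tau Q\circ d\tau=-\partial_xQ$, and the right side has rank $c$. So there are local coordinates $(z,t)$ on $T$, with $t\in\bC^c$, for which $\partial Q/\partial t$ is invertible. There are $\dim T-c\le r-1$ coordinates $z$. Write $\tau(x)=(G(x),t(x))$ and take $\Phi=F|_T$. This is the required superposition.
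\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:step} with $r=1$ to each subdomain of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
(a) Superpositions can be composed. Indeed, suppose that $F$ is a superposition over $G$ with data $(\Phi,Q)$ of size $c$, and that $G$ is one over $G'$ with data $(\Phi',Q')$ of size $c'$. The system
\[
Q(\Phi'(z',t'),t,x)=0,\qquad Q'(z',t',x)=0
\]
has an invertible block triangular Jacobian in $(t,t')$. It exhibits $F$ as a superposition over $G'$ of size $c+c'$.

Start, on any subdomain, with $G=F$ and $c=0$. As long as $G$ is not $(\mu(c),k)$-universal, apply Proposition~\ref{prop:step} to it and compose. Each step shortens $G$ and increases $c$ by an amount bounded in terms of $r$, $k$ and $\mu(c)$. The process ends after at most $r$ steps.

(b) Let $G$ have $s<r$ components, and fix $x$ in the neighborhood where the superposition holds. By implicit differentiation, the $k$-jet of $F(x+Au)$ is a rational function, independent of $A$, of two pieces of data. One is the $k$-jet of $G(x+Au)$. The other is the list of Taylor coefficients of $Q(z,t,x+Au)$ of order $\le k$ in $(z,t)$ at $(G(x),t(x))$; these are $c\binom{s+c+k}{k}$ polynomials of degree $<k$ in $u$. So the jets of $F$ lie in a variety of dimension at most $s\dim J(m,k)+O_{r,c,k}(m^{k-1})$. For large $m$ this is less than $r\dim J(m,k)$.
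\end{proof}

\section{Proofs of the global theorems}\label{sec:lines}

We first bound the degree of a variety that is connected by short chains of lines. Let $L\subset\bC^N$ be an irreducible variety of dimension $d$. A {\bf free chain} of length $j\ge1$ consists of smooth points $x_0,\ldots,x_j$ of $L$ and germs of submanifolds $R_i\subset L\times L$ at $(x_{i-1},x_i)$ such that:
\begin{enumerate}
\item[(C1)] for $(x,y)\in R_i$ and $t\in\bC$, the point $x+t(y-x)$ lies in $L$;
\item[(C2)] both projections $R_i\to L$ are submersions;
\item[(C3)] on the manifold of sequences $(y_0,\ldots,y_j)$ with $y_0=x_0$ and $(y_{i-1},y_i)\in R_i$, the map to $y_j\in L$ is a submersion.
\end{enumerate}
The first lemma is a version of the multiplicity estimates in \cite{KMM,HK}.

\begin{lemma}\label{lem:mult}
If $L$ has a free chain of length $j$ then $\deg L\le j^d$.
\end{lemma}

\begin{proof}
Let $p$ be a polynomial of degree at most $D$, let $(x,y)\in R_i$, and suppose that $p|_L$ vanishes to order at least $\nu$ at $x$. By (C2), $R_i$ contains the graph of a local biholomorphism $\psi$ of $L$ with $\psi(x)=y$. For $x'\in L$ near $x$, write
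\[
p\big(x'+t(\psi(x')-x')\big)=\sum_{l=0}^Da_l(x')t^l.
\]
By (C1) the left side vanishes to order at least $\nu$ at $(x',t)=(x,0)$. So each $a_l$ vanishes to order at least $\nu-D$ at $x$. Setting $t=1$ shows that $p|_L$ vanishes to order at least $\nu-D$ at $y$.

It follows from (C3) that if $p|_L$ vanishes to order greater than $jD$ at $x_0$, then it vanishes on an open subset of $L$, and hence on $L$. The Hilbert function of $L$ is therefore at most $\binom{jD+d}{d}$. Now let $D\to\infty$.
\end{proof}

The second lemma removes the dependence on $d$.

\begin{lemma}\label{lem:slice}
If $L$ has a free chain of length $j$ in which each $R_i$ has codimension at most $c$ in $L\times L$, then $\deg L\le j^{j+2c}$.
\end{lemma}

\begin{proof}
Put $d'=j+2c$. By Lemma~\ref{lem:mult} we may assume $d>d'$. It suffices to find a free chain of length $j$ in $L\cap\Lambda$ for a non-empty open set of affine subspaces $\Lambda$ of codimension $d-d'$. Indeed, by Bertini's theorem a general such section is irreducible of dimension $d'$ and has the same degree as $L$.

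Let $T_i$ be the tangent space of $L$ at $x_i$. By (C2), the tangent space of $R_i$ is given by an equation $\alpha_i(a)=\beta_i(b)$, where $\alpha_i\colon T_{i-1}\to\bC^{c_i}$ and $\beta_i\colon T_i\to\bC^{c_i}$ are surjective and $c_i\le c$. Let $\gamma_i=(\beta_i,\alpha_{i+1})$, omitting the undefined entry when $i$ is $0$ or $j$. This is a linear map on $T_i$ of rank at most $2c$. After moving the chain slightly, we may assume that these ranks are constant on nearby chains.

Say that a linear subspace $W\subset\bC^N$ is {\it adapted} to the chain if
\[
W+T_i=\bC^N\quad\text{and}\quad\gamma_i(W\cap T_i)=\gamma_i(T_i)\qquad\text{for all $i$}.
\]
This is an open condition on the chain and on $W$. A general subspace of dimension $N-d+2c$ is adapted, and so is every subspace containing it. Hence there is an adapted $W$ of dimension $N-d+d'$ that contains the $j$ vectors $x_i-x_0$. Put $\Lambda=x_0+W$.

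The section $L\cap\Lambda$ is smooth at $x_i$, with tangent space $W\cap T_i$, and the maps $\alpha_i$ and $\beta_i$ stay surjective on these spaces. So the germs $R_i\cap(\Lambda\times\Lambda)$ are manifolds satisfying (C1) and (C2) for $L\cap\Lambda$. Given $a_j\in W\cap T_j$, condition (C3) for $L$ provides vectors $a_i\in T_i$ with $a_0=0$ and $\alpha_i(a_{i-1})=\beta_i(a_i)$. For $0<i<j$ we can replace $a_i$ by a vector of $W\cap T_i$ with the same image under $\gamma_i$. This proves (C3) for $L\cap\Lambda$.

Finally, let $\Lambda'$ be close to $\Lambda$. Choose a point of $L\cap\Lambda'$ close to $x_0$. Since the $\beta_i$ are surjective on $W\cap T_i$, the implicit function theorem extends it, one step at a time, to a chain in $\Lambda'$ close to the given one. The direction of $\Lambda'$ is adapted to the new chain, so the argument above applies to $\Lambda'$.
\end{proof}

We now construct the fibration. The construction follows the usual one for quotients by chains of curves \cite{Ca,KMM}, except that we allow only generic chains.

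\begin{proposition}[Theorem~\ref{thm:segre}]\label{prop:fib}
Let $X\subset\bC^N$ be irreducible of dimension $n$, covered by an irreducible family $\cL$ of lines of dimension $2n-2-c$. Let $f$ be a rational function on $X$ that is constant on the general line of $\cL$. Then $f$ factors through a dominant rational map $\pi\colon X\dashrightarrow T$ with $\dim T\le c$ whose general fiber is irreducible of degree at most $(c+1)^{3c+1}$.
\end{proposition}

\begin{proof}
Let $R\subset X\times X$ be the closure of the set of pairs of points lying on a line of $\cL$. It is irreducible of dimension $2n-c$ and dominates both factors. Fix a countable algebraically closed field $K\subset\bC$ over which $X$, $\cL$ and $f$ are defined. If $x\in X$ is generic over $K$, every component of the fiber $R_x$ is a cone with vertex $x$, of dimension $n-c$.

Call $x_0,\ldots,x_j$ a {\it generic chain} if $x_0$ is generic in $X$ over $K$, and each $x_i$ with $i\ge1$ lies in $R_{x_{i-1}}$ and has transcendence degree $n-c$ over $K(x_0,\ldots,x_{i-1})$. Each pair $(x_{i-1},x_i)$ is then generic in $R$, and each $x_i$ is generic in $X$. The {\it locus} of the chain is the smallest variety containing $x_j$ that is defined over $K_1=\overline{K(x_0)}$. It is irreducible. Extending the chain can only enlarge its locus, because $x_{j+1}$ is a generic point of a cone that contains $x_j$. A chain of length one has a locus of dimension $n-c$. So there is a generic chain, of length $1\le j\le c+1$, whose locus $L$ is unchanged by every extension by one step. We fix such a chain.

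Let $y$ be generic in $L$ over $K_1$, and let $y'\in R_y$ have transcendence degree $n-c$ over $K_1(y)$. Then $y'$ is again generic in $L$ over $K_1$. For $y=x_j$ this is the choice of $L$, and every other $y$ is conjugate to $x_j$ under $\Aut(\bC/K_1)$. Any generic chain starting at $y$ can be taken independent of $K_1$ over $K(y)$ without changing its locus. By induction it then stays in $L$, and so its locus is contained in $L$. One such chain has a locus of dimension $\dim L$, since $y$ is conjugate to $x_0$ over $K$. Thus $L$ is the largest locus of a generic chain starting at $y$.

By conjugation, every generic point $x$ of $X$ has a largest locus $L(x)$. It contains $x$ and has dimension $\dim L$; in particular $L(x_0)=L$. Being canonical, $L(x)$ is defined over $K(x)$, and its Chow coordinates define a dominant rational map $\pi\colon X\dashrightarrow T$. We have $x\in L(x)$, and $L(y)=L$ for $y$ generic in $L$. Hence $L$ is the closure of the fiber of $\pi$ through $x_0$. So the general fiber is irreducible and $\dim T=n-\dim L\le c$. We also have $L(y')=L(y)$ in the previous paragraph, so the two pullbacks of $\pi$ to $R$ agree. Since $f(x_j)=f(x_0)\in K_1$, the function $f$ is constant on $L$, and therefore factors through $\pi$.

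It remains to check that $x_0,\ldots,x_j$ is a free chain in $L$. By generic smoothness, $\pi$ is a submersion at each $x_i$, and both projections of $R$ are submersions at $(x_{i-1},x_i)$. Let $R_i$ be the germ at this point of $R\cap(L\times X)=R\cap(X\times L)$. It satisfies (C2), and its codimension in $L\times L$ is $\dim L-(n-c)\le c$. If $(x,y)\in R_i$ then $(x,x+t(y-x))\in R_i$ for $t$ near $1$, which gives (C1) because $L$ is Zariski closed. Finally, our chain is a generic point, over $K_1$, of a component of the variety of chains starting at $x_0$, and this component dominates $L$. So (C3) holds by generic smoothness. Lemma~\ref{lem:slice} gives $\deg L\le j^{j+2c}\le(c+1)^{3c+1}$.
\end{proof}

Theorem~\ref{thm:segre} is the case where $f$ is constant.

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
If $n\le c$, use the identity map of $V$. Otherwise, Proposition~\ref{prop:cone} shows that for almost all $x$ the lines through $x$ on which $f$ is constant sweep out a set of dimension at least $n-c>0$. The lines on which $f$ is constant form a constructible family. Some irreducible component of it therefore covers $V$ and has dimension at least $2n-2-c$. Apply Proposition~\ref{prop:fib} with $X=V$.
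\end{proof}

\section{Two computations of envelope rank}\label{sec:ex}

The first example completes the proof of Theorem~\ref{thm:erk}.

\begin{proposition}\label{prop:exp}
The function $f=e^{x_1}+\cdots+e^{x_n}$ has $\erk_k(f)\ge n/(k-1)$. It is not $(m,k)$-universal if $mn<\binom{m+k}{k}-1$.
\end{proposition}

\begin{proof}
The form $f^{[k]}_x(v)=\sum e^{x_i}v_i^k/k!$ is singular only at the origin. So $b_k(f)=n$, and Proposition~\ref{prop:sing} applies. The inequality in the second assertion says that $\dim\Hom(\bC^m,V)<\dim J(m,k)$.
\end{proof}

We may take $n\sim m^{k-1}/k!$, whereas $\binom{m+k}{k-1}\sim m^{k-1}/(k-1)!$. As $m\to\infty$, the bound in Theorem~\ref{thm:erk}(a) is thus within a factor $k(k-1)+o(1)$ of the truth.

The second example is the determinant, which is singular in codimension four whatever the size of the matrix.

\begin{proposition}
Let $f$ be the determinant on $d\times d$ matrices, and let $2\le k\le d$. Then
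\[
\frac{d^2}{(k-1)^2}-1\le\erk_k(f)\le d^2.
\]
\end{proposition}

\begin{proof}
The upper bound follows from $\erk_k(f)\le b_k(f)\le\dim V$. At the identity matrix, $f^{[k]}(v)=e_k(v)$ is the $k$th elementary symmetric function of the eigenvalues of $v$. Its differential is
\[
w\mapsto\tr\Big(w\sum_{i=0}^{k-1}(-1)^ie_{k-1-i}(v)\,v^i\Big).
\]
So a matrix $v\in\Sing(e_k)$ has a minimal polynomial of degree at most $k-1$. For each eigenvalue, take the transpose of the partition given by the sizes of its Jordan blocks. These transposes have at most $k-1$ parts in all, and the parts add up to $d$. The dimension of the centralizer of $v$ is the sum of their squares, so it is at least $d^2/(k-1)$. The conjugacy classes in question depend on at most $k-1$ parameters. Hence $b_k(f)\ge d^2/(k-1)-(k-1)$, and Proposition~\ref{prop:sing} gives the lower bound.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:erk}, the determinant is $(m,k)$-universal as soon as $d$ exceeds a constant, depending on $k$, times $m^{(k-1)/2}$. Comparing $md^2$ with $\dim J(m,k)$ shows that this exponent cannot be lowered.
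\end{remark}

\end{document}
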